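\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Stability shifting through blow-up for the Muskat problem:\\ Stable to Unstable to Singular and back to Stable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a solution of the Muskat problem can start in the stable regime, turn over, blow up any prescribed number of times, and still return to the stable regime. At each singular time the curvature becomes infinite at one point, at the self-similar rate, and yet the limiting interface is analytic. These singularities destroy backward uniqueness: an infinite-parameter family of distinct analytic graphs evolves into one and the same analytic graph. Solutions with such a singularity exist arbitrarily close to every solution that turns over transversally.

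\vskip 0.3cm
\textit{Keywords: Muskat problem, interface, Rayleigh-Taylor, blow-up, backward uniqueness}
\end{abstract}

\section{Introduction}

Consider two incompressible fluids of equal viscosity and constant densities $\rho^+<\rho^-$ filling a two dimensional porous medium. Once the physical constants are scaled out, the velocity $v$, the pressure $p$ and the density $\rho$ obey
\begin{equation}\label{ipm}
v=-\nabla p-(0,\rho),\qquad \nabla\cdot v=0,\qquad \pa_t\rho+v\cdot\nabla\rho=0 .
\end{equation}
The Muskat problem \cite{Mu} asks for the motion of the curve $z=z^1+iz^2$ that separates the fluids. We take this curve horizontally periodic, $z(\al+2\pi,t)=z(\al,t)+2\pi$, with density $\rho^-$ far below it, and choose the unit of time so that $\rho^--\rho^+=2$. With $\T=\R/2\pi\Z$, the contour equation is \cite{CG,CCFGL}
\begin{equation}\label{contour}
\pa_tz(\al)=\frac1{2\pi}\int_\T\frac{\sin(z^1(\al)-z^1(\beta))\,(\pa_\al z(\al)-\pa_\beta z(\beta))}{\cosh(z^2(\al)-z^2(\beta))-\cos(z^1(\al)-z^1(\beta))}\,d\beta .
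\end{equation}
Its tangential component only selects a parametrization. Its normal component reads (see the appendix)
\begin{equation}\label{muskat}
\Im\big(\overline{\pa_\al z}\,\pa_tz\big)=-\pa_\al\psi[z],\qquad
\psi[z](\al)=\frac1\pi\int_\T\log\Big|\sin\frac{z(\al)-z(\beta)}2\Big|\,\pa_\beta z^2(\beta)\,d\beta .
\end{equation}
An \emph{analytic solution} will be a family of chord-arc curves which satisfies \eqref{muskat} and which, locally in time, is a $C^1$ function of $t$ with values in the bounded holomorphic functions on a strip around $\R$ (after subtracting its linear part).

The Rayleigh-Taylor function of the interface is $2\pa_\al z^1$. The curve is \emph{stable} if $\pa_\al z^1>0$ everywhere, and then it is a graph. We call it \emph{overturned} if $\pa_\al z^1<0$ somewhere. We say that an analytic solution \emph{turns transversally} at time $t'$ if it is stable for $t<t'$, the function $\pa_\al z^1(\cdot,t')$ has zeros, and $\pa_t\pa_\al z^1<0$ at all of them.

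The problem is locally well posed for stable data \cite{CG}, even in the critical space $H^{3/2}$ \cite{AN}. Solutions are global if the initial slope is less than $1$ \cite{Ca}, and remain regular while their slope is uniformly continuous \cite{CGSV}. Stable solutions become analytic instantly, and some of them turn over in finite time \cite{CCFGL}. Smooth overturned solutions must be analytic away from their vertical tangents \cite{Sh}. On the half-plane, singularities can form in the stable regime when the interface touches the bottom \cite{Zl}.

Two different fates are known for an interface that has turned over. Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} found a solution that breaks down: at its final time it is $C^3$ but not $C^4$. It has been continued past that time as a mixing solution, in which the sharp interface is lost \cite{CFM}. On the other hand, C\'ordoba, G\'omez-Serrano and Zlato\v s found a solution that stays analytic and returns to the stable regime \cite{CGZ2}, having earlier obtained the opposite double shift \cite{CGZ1}. This leaves some basic questions. Can the curvature itself blow up? Does a singularity put an end to the sharp interface, or can the interface still recover? And when an interface does recover, does its final shape determine its initial one?

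We answer these questions in Theorem \ref{main}. The curvature can blow up, and the interface can survive this as a sharp, analytic curve and become a stable graph again. That graph can have an infinite-parameter family of stable ancestors. The phenomenon is not tied to one example: by Theorem \ref{general}, every overturned analytic solution is the continuation of solutions that blow up, and every transversally turning solution is a limit of initially stable solutions that blow up and then coincide with it. The scale invariant norms $W^{1,\infty}$ and $H^{3/2}$ stay bounded throughout. Reversing time, we also obtain nonuniqueness from analytic stable data (Theorem \ref{forward}).

Our singularities form on the overturned part of the curve, and from special data. We do not decide whether a graph of bounded slope can become singular while it remains stable.

The proof follows a singularity of the complex extension of the interface until it reaches the real axis. This point of view is classical for one-phase Hele-Shaw flow \cite{Ta}. For the Muskat problem it underlies \cite{SCH,CCFG}, and complex characteristics are central to \cite{Sh}. In \cite{SCH,CCFG} a weak singularity is prescribed at the final time and the equation is solved backwards. That cannot work here, since our final curve is analytic and carries no trace of the blow-up. Instead we use a double pole which interacts nonlinearly with its mirror image, in such a way that its strength and its distance to the real axis vanish together. Separating the stable from the unstable modes of a blow-up profile is a standard device; see for instance \cite{MZ}.

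Section \ref{sec:main} states the results and reduces them to Lemma \ref{key}, which is proved in Section \ref{sec:tech}. The appendix derives the form of the equation used there.

\section{The main result}\label{sec:main}

Let $\kappa$ denote the curvature, and let $\cM$ be the Hilbert cube of complex sequences $\mu=(\mu_n)_{n\ge2}$ with $|\mu_n|\le n^{-2}$.

\begin{theorem}\label{main}
For every $N\ge1$ there are times $t_-<t_1<\dots<t_N<t_+$ and a family $(z_\mu)_{\mu\in\cM}$ of interfaces, continuous on $\R\times[t_-,t_+]$, with the following properties.
\begin{enumerate}
\item Each $z_\mu$ is an analytic solution on $[t_-,t_1),[t_1,t_2),\dots,[t_N,t_+]$. Its chord-arc constant and the $W^{1,\infty}\cap H^{3/2}$ norm of $z_\mu-\al$ are bounded on $[t_-,t_+]$.
\item Each $z_\mu$ is stable near $t_-$ and near $t_+$, and overturned near every $t_j$.
\item As $t\uparrow t_j$, the curvature blows up at exactly one point of $\T$, and $\|\kappa(\cdot,t)\|_{L^\infty}$ is comparable to $(t_j-t)^{-1}$.
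\item The initial curves $z_\mu(\cdot,t_-)$ are pairwise distinct, but all the $z_\mu$ coincide for $t\ge t_1$.
\end{enumerate}
\end{theorem}

In particular, the interface is an analytic curve at every single time, the singular ones included. The density is continuous in time with values in $L^1_{\rm loc}$, so each $z_\mu$ gives a weak solution of \eqref{ipm} on the whole interval, with no mixing.

Let $Z$ be an analytic solution near time $t_0$. We say that an analytic solution $z$ on $[t_-,t_0)$ \emph{collapses onto $Z$ at time $t_0$} if three conditions hold. First, its chord-arc constant and $\|z-Z\|_{W^{1,\infty}\cap H^{3/2}}$ are bounded. Second, $z-Z\to0$ as $t\uparrow t_0$, uniformly on $\T$ and smoothly away from one point. Third, $\|\kappa\|_{L^\infty}$ is comparable to $(t_0-t)^{-1}$ near $t_0$. Such a $z$ can be continued by $Z$ for as long as $Z$ exists.

\begin{theorem}\label{general}
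Let $Z$ be an analytic solution on an open time interval.
\begin{enumerate}
\item If $Z(\cdot,t_0)$ is overturned, then for some $t_-<t_0$ there are solutions $(z_\mu)_{\mu\in\cM}$ on $[t_-,t_0)$, with pairwise distinct initial curves, which collapse onto $Z$ at time $t_0$.
\item If $Z$ turns transversally at time $0$, then for every small $t_0>0$ this holds with $t_-=-t_0/2$, and with solutions $z_\mu$ that are stable at $t_-$ and turn transversally before $t_0$. Their initial data can be taken arbitrarily close to $Z(\cdot,t_-)$, uniformly on a fixed complex strip.
\end{enumerate}
\end{theorem}

Here is the mechanism. Near a point where $Z$ is barely overturned, with $\pa_\al Z^1\approx-\ep$, displace the curve in the normal direction by $2\Re[\,iq(\al-a)^{-2}]$, where $q>0$ and $d=\Im a>0$. The slope of this ripple is proportional to $\sigma=q/2d^3$. The instability pulls the pole $a$ towards the real axis, while the mirror pole $\bar a$ repels and weakens it. To leading order,
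\[
\dot d=-\ep+\sigma,\qquad d\,\dot\sigma=\sigma\Big(3\ep-\frac92\sigma\Big).
\]
However small $\sigma$ is initially, it tends to $2\ep/3$, and $d$ vanishes in finite time with speed $\ep/3$. The ripple shrinks to a point with a fixed slope. The same compression wipes out any higher order poles added at $a$, and these are the parameters $\mu$.

To state this precisely, we attach to $Z$ its \emph{characteristic speed} $c(\al,t)$, defined in Lemma \ref{form} below. It is continuous in $t$, holomorphic in $\al$ on a strip, and satisfies
\begin{equation}\label{imc}
\Im c=\frac{\pa_\al Z^1}{|\pa_\al Z|^2}\qquad\text{for real }\al .
\end{equation}
The constants in $O(\cdot)$, and those denoted by $C$, depend only on $Z$. In the next lemma we also allow $Z(\al+2\pi,t)=Z(\al,t)-2\pi$.

\begin{lemma}\label{key}
Let $Z$ be an analytic solution near $t=0$ with $\pa_\al Z(0,0)=i$, and let $\theta>0$ be small enough. Let $t_-<t_0$ and $\al_0$ lie in $[-\theta^4,\theta^4]$. Assume that $\ep:=-\Im c(\al_0,t_0)>0$, and that the solution of
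\[
\dot\gamma=c(\gamma,t),\qquad\gamma(t_0)=\al_0,
\]
has $\Im\gamma>0$ on $[t_-,t_0)$. Then for every small $\nu>0$ there are analytic solutions $z=z_\mu$, $\mu\in\cM$, on $[t_-,t_0)$, with pairwise distinct initial curves, such that the following hold.
\begin{enumerate}
\item We have $\|z-Z\|_{W^{1,\infty}\cap H^{3/2}}\le C\ep$. As $t\uparrow t_0$, $z-Z\to0$ uniformly, and smoothly away from $\al_0$.
\item There is $a(t)\to\al_0$ such that, for $t$ close to $t_0$, we have $d:=\Im a=\frac\ep3(t_0-t)(1+O(\theta))$ and, with $s=(\al-\Re a)/d$,
\begin{align}
(t_0-t)\,\kappa(\al,t)&=\frac{192\,s(1-s^2)}{(1+s^2)^4}+O(\theta)&&\text{for }|\al-\Re a|\le\pi,\label{curv}\\
\ep^{-1}\pa_\al z^1(\al,t)&=-1+\frac{16}3\,\frac{1-3s^2}{(1+s^2)^3}+O(\theta)&&\text{for }|s|\le2.\label{slope}
\end{align}
\item For each $t'<t_0$, we have $z\to Z$ and $\pa_tz\to\pa_tZ$ as $\nu\to0$, uniformly in $\mu$, in $t\in[t_-,t']$, and in $\al$ on a strip independent of $\nu$.
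\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{general}]
Equation \eqref{muskat} is invariant under translations, under time independent increasing changes of parameter, and under $z(\al,t)\mapsto-\overline{z(-\al,t)}$. So any given vertical tangent can be normalized to $\pa_\al Z(0,0)=i$. Since $\ep\le C\theta^4$, the solutions in Lemma \ref{key} are uniformly chord-arc and collapse onto $Z$.

For 1., normalize at a boundary point of the set where $\pa_\al Z^1(\cdot,t_0)<0$, so that $t_0=0$. Take $\al_0$ in that set with $|\al_0|\le\theta^4$. Then $\ep>0$ and $\Im\dot\gamma(t_0)=-\ep$, so Lemma \ref{key} applies for $t_-$ close to $t_0$.

For 2., normalize at a zero of $\pa_\al Z^1(\cdot,0)$. This function is nonnegative, so $\pa_\al^2Z^1(0,0)=0$. Put $k=-\pa_t\pa_\al Z^1(0,0)>0$ and $\al_0=0$. On $[-t_0/2,t_0]$ we have $|\gamma|\le Ct_0$, so \eqref{imc} gives
\[
\Im\dot\gamma=-kt+o(t_0)+O(|\Im\gamma|).
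\]
It follows that $|\Im\gamma|\le Ct_0^2$, that $\ep=kt_0+o(t_0)>0$, and that
\[
\Im\gamma(t)=(t_0-t)\Big(\frac k2(t_0+t)+o(t_0)\Big)>0\qquad\text{for }-\frac{t_0}2\le t<t_0 .
\]
Thus Lemma \ref{key} applies with $t_-=-t_0/2$. By its part 3, for small $\nu$ the solution $z_\mu$ is stable at $t_-$, its first vertical tangents appear close to those of $Z$ in space and time, and $\pa_t\pa_\al z_\mu^1<0$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start from the solutions of \cite[Lemma 2.2 and proof of Theorem 2.1]{CGZ2}; this is the only computer-assisted input in the paper. There are $T,k,K>0$ such that for every small $\delta>0$ there is an analytic solution $Z$ on $(-T,T)$ for which $w=\pa_\al Z^1$ is even in $\al$ and satisfies
\[
w(\al,0)=1-(1+\delta)\cos\al,\quad \pa_tw(0,0)=0,\quad\pa_t^2w(0,0)\ge k,\quad|\pa_tw|+|\pa_t\pa_\al^2w|+|\pa_t^3w|\le K .
\]
Decrease $T$, independently of $\delta$, so that $w>0$ for $1\le|\al|\le\pi$, $\pa_\al^2w>0$ for $|\al|\le1$, and $\pa_t^2w(0,t)\ge k/2$. Then $Z$ is stable exactly when $w(0,t)>0$. For small $\delta$ the convex function $w(0,\cdot)$ has two simple zeros $t'<0<t''$. Hence $Z$ turns transversally at $t'$ and is stable again for $t>t''$. Fix $t_+\in(t'',T)$.

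Apply part 2 of Theorem \ref{general}, with a collapse time $t_N$ slightly larger than $t'$, and continue the resulting solutions by $Z$ on $[t_N,t_+]$. This proves the case $N=1$. Each of these solutions again turns transversally. We may therefore apply the same theorem to one of them, with a collapse time $t_{N-1}<t_N$ just after its own turning time. We repeat this, and keep the whole family at the $N$-th step.
\end{proof}

Finally we reverse time. Suppose that $Z$ is stable for $t<0$ and has a vertical tangent at $(\al,t)=(0,0)$. The curve $Z(-\al,-t)$ also satisfies \eqref{muskat}, with period $-2\pi$, and the $\al$-derivative of its first component is negative for $t>0$. So Lemma \ref{key} applies to it, with $\al_0=0$, at every small positive time, on a sufficiently short interval. Undo the reversal. By \eqref{slope} at $s=0$, the new solutions are overturned right after their initial time. By part 3 of the lemma, they are stable at their final time if $\nu$ is small. This proves the following.

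\begin{theorem}\label{forward}
Let $Z$ be an analytic solution which is stable for $t<0$ and has a vertical tangent at time $0$. For every $t_0<0$ close to $0$ there are $t_+\in(t_0,0)$ and pairwise distinct analytic solutions $(z_\mu)_{\mu\in\cM}$ on $(t_0,t_+]$, bounded in $W^{1,\infty}\cap H^{3/2}$ and uniformly chord-arc, which converge uniformly to the stable analytic graph $Z(\cdot,t_0)$ as $t\downarrow t_0$. Each of them is overturned for $t$ close to $t_0$ and stable at $t_+$.
\end{theorem}

\section{Technical details of the construction}\label{sec:tech}

This section proves Lemma \ref{key}. We write $\|\al\|=\operatorname{dist}(\al,2\pi\Z)$, and omit $t$ when it is fixed.

\subsection{The equation as a conservation law}

We use area preserving coordinates around $Z$. For small real $\eta$ let
\[
\Phi(\al,\eta)=Z+i\phi\,\pa_\al Z,\qquad\text{where }\phi\text{ is the small root of}\quad|\pa_\al Z|^2\phi+\tfrac12\Im\big(\overline{\pa_\al^2Z}\,\pa_\al Z\big)\phi^2=\eta .
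\]
Then $\Im(\overline{\pa_\al\Phi}\,\pa_\eta\Phi)=1$. At $\al=\eta=t=0$ we have $\pa_\al\Phi=i$ and $\pa_\eta\Phi=-1$. Set
\[
\chi(\al,\eta)=-\psi[Z](\al)+\int_0^\eta\Im\big(\overline{\pa_\eta\Phi}\,\pa_t\Phi\big)\,d\eta' .
\]
Write $\Phi=X+iY$, extend $X,Y,\chi$ holomorphically in $(\al,\eta)$, and put $\Phi^*=X-iY$. Since $Z$ is analytic and chord-arc, there are $r,c_0>0$ such that, for small $|t|$,
\begin{equation}\label{chord}
\Big|\sin\frac{\Phi(\al,\eta)-\Phi(\beta,\zeta)}2\Big|\ge c_0\|\al-\beta\|\qquad\text{if }|\Im\al|,|\Im\beta|\le2r\text{ and }|\eta|,|\zeta|\le c_0\|\al-\beta\|,
\end{equation}
and likewise for $\Phi^*$.

We look for $z(\al)=\Phi(\al,h(\al))$, with $h$ real, periodic, analytic, and small in $C^1$. For $\Im\al>0$, and wherever the integrand is regular, define
\begin{equation}\label{defH}
\cH_h(\al,\eta)=(\chi+iY)(\al,\eta)+\frac1{4\pi}\int_\T\Big[\cot\frac{\Phi(\al,\eta)-z(\beta)}2\,z'(\beta)+\cot\frac{\Phi^*(\al,\eta)-\overline{z(\beta)}}2\,\overline{z'(\beta)}\Big]z^2(\beta)\,d\beta .
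\end{equation}
Here $z^2$ is, as always, the second component of $z$. The following identities are proved in the appendix.

\begin{lemma}\label{form}
\begin{enumerate}
\item The function $J(\al)=\cH_h(\al,h(\al))$ has real boundary values on $\R$, and $z$ satisfies \eqref{muskat} if and only if $\pa_th+\pa_\al J=0$ there.
\item $\cH_0$ extends holomorphically to $|\Im\al|\le3r/2$, $|\eta|\le c_0r/2$. We have $\cH_0(\al,0)=0$, and $c(\al):=\pa_\eta\cH_0(\al,0)$ satisfies \eqref{imc}.
\item If $0<\Im\al\le3r/2$ and $|\eta|,\|h\|_{L^\infty(\R)}\le c_0\Im\al$, then
\begin{equation}\label{diff}
(\cH_h-\cH_0)(\al,\eta)=\int_\T\int_0^{h(\beta)}\cK(\al,\eta;\beta,\zeta)\,d\zeta\,d\beta,
\end{equation}
where $\displaystyle\cK=\frac1{4\pi}\Big[\cot\frac{\Phi(\al,\eta)-\Phi(\beta,\zeta)}2+\cot\frac{\Phi^*(\al,\eta)-\Phi^*(\beta,\zeta)}2\Big]$.
\end{enumerate}
\end{lemma}

\subsection{The ansatz}

The hypotheses of Lemma \ref{key} give $\ep+|\gamma|\le C\theta^4$. Put
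\[
\ell(t)=\min\{\nu,\ep(t_0-t)\},\qquad t_*=t_0-\nu/\ep .
\]
Since $\Im\dot\gamma(t_0)=-\ep$, for all small $\nu$ we have $\nu\le\theta\ep$, $t_*>t_-$, and
\begin{equation}\label{nu}
\begin{aligned}
&\Im\gamma\ge0.99\,\ell&&\text{on }[t_-,t_0),\\
&\Im\gamma\le1.01\,\ell\quad\text{and}\quad|\Im c(\al,t)+\ep|\le\theta\ep&&\text{for }t\in[t_*,t_0),\ |\al-\gamma(t)|\le\nu .
\end{aligned}
\end{equation}

A \emph{state} at time $t$ consists of complex numbers $a$, $q=|q|e^{i\omega}$, $(f_n)_{n\ge1}$ and $(b_k)_{k\ge1}$ such that
\begin{equation}\label{state}
|a-\gamma|\le\tfrac45\ell,\quad|\omega|\le\tfrac1{10},\quad|f_n|\le n^{-2},\quad|b_k|\le\ell^3k^{-2},\quad0<|q|\le\ell^3,\quad\sigma\le\tfrac34\ep .
\end{equation}
Here and below
\[
d=\Im a,\qquad\sigma=\frac{|q|}{2d^3},\qquad\lambda=\frac{3\sigma}{2d},\qquad R=e^{t/\theta}\Big(\frac{|q|}\theta\Big)^{1/3},\qquad r_t=r+\frac t\theta .
\]
Because $|t|\le\theta^4$ and $\sigma\le C\theta^4$, we have
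\begin{equation}\label{sizes}
\ell/6\le d\le C\theta^4,\qquad R\le C\theta d,\qquad|q|\le2\theta R^3,\qquad|r_t-r|\le\theta^3 .
\end{equation}
Also $d\le2\ell$ for $t\ge t_*$. With $\xi=\al-a$, $f_0=1$ and $m^*(\al)=\overline{m(\bar\al)}$, the state defines
\begin{gather*}
m(\al)=\frac{iq}{\xi^2}\sum_{n\ge0}f_n\Big(\frac R\xi\Big)^n,\qquad b(\al)=\sum_{k\ge1}e^{-kr_t}\big(b_ke^{-ik\al}+\overline{b_k}e^{ik\al}\big),\\
h(\al)=b(\al)+\sum_{j\in\Z}(m+m^*)(\al+2\pi j).
\end{gather*}
Let $D$ be the strip $|\Im\al|<r_t$ with the closed discs of radius $R$ around $a+2\pi\Z$ and $\bar a+2\pi\Z$ removed. Then $h$ is real on $\R$, holomorphic in $D$, and continuous on $\overline D$. Since $|m|\le3|q||\xi|^{-2}$, we have
\begin{equation}\label{hbounds}
\begin{aligned}
|h|&\le C\theta d&&\text{on }\overline D,\\
|\pa_\al^jh|&\le C\big(|q|\,\|\al-a\|^{-2-j}+\ell^3\big)&&\text{for }|\Im\al|\le d/2,\ j=0,1,2,\\
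|g|&\le C(\sigma d+\ell^3)&&\text{for }|\xi|\le d,\text{ where }g:=h-m .
\end{aligned}
\end{equation}
Note that $g$ is holomorphic in the whole disc $|\xi|\le d$.

We claim that $J$ is holomorphic in $D$. If $\Im\al\ge d/2$, then \eqref{chord} and the first line of \eqref{hbounds} show that the integrand in \eqref{defH} is regular at $\eta=h(\al)$. On the strip $|\Im\al|\le d/2$, the function $\Phi(\al,h(\al))-\Phi(\al,0)$ has Lipschitz constant $O(\theta)$, and so does its counterpart for $\Phi^*$. Hence \eqref{chord} with $\eta=\zeta=0$ gives the same conclusion for $0<\Im\al\le d/2$. The claim follows from part 1 of Lemma \ref{form} and Schwarz reflection.

\subsection{Estimates at a fixed time}

\emph{The velocity near the pole.} Let $|\xi|\le d/2$ and $|\eta|\le c_0d/2$. For real $\beta$ we have $\|\al-\beta\|\ge\frac12\|\beta-a\|\ge d/2$, so the kernel in \eqref{diff} is $O(\|\beta-a\|^{-1})$. By \eqref{hbounds},
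\begin{equation}\label{Hnear}
|\cH_h-\cH_0|\le C(\sigma d+\ell^3/d)\le C(\lambda+1)d^2 .
\end{equation}
For $|\xi|\le d/4$ set
\[
U(\al)=\pa_\eta\cH_h(\al,g(\al)),\qquad H_k(\al)=\frac1{k!}\pa_\eta^k\cH_h(\al,g(\al))\quad(k\ge2).
\]
Cauchy's estimates and \eqref{Hnear} give
\begin{equation}\label{Hk}
|H_k|\le C(\lambda+1)(C/d)^{k-2}.
\end{equation}

Next we compute $U$. First, $\pa_\eta\cH_0(\al,g)=c(\al)+O(\sigma d+\ell^3)$. Second, let $|\beta-\Re a|\le\pi$, $\eta=g(\al)$ and $|\zeta|\le|h(\beta)|$. Then $|\eta|+|\zeta|\le C\theta|\al-\beta|$, so
\[
\Phi(\al,\eta)-\Phi(\beta,\zeta)=i(\al-\beta)\big(1+O(\theta+|\beta-a|)\big),\qquad\pa_\eta\Phi(\al,\eta)=-1+O(\theta).
\]
The same holds for $\Phi^*$, with $-i$ in place of $i$. Together with \eqref{chord}, this yields
\[
\pa_\eta\cK=-\frac{1+O(\theta+|\beta-a|)}{\pi(\al-\beta)^2}.
\]
Third, $R\le C\theta d$ implies
\[
h(\beta)=\frac{iq}{(\beta-a)^2}-\frac{i\bar q}{(\beta-\bar a)^2}+O\Big(\frac{\theta|q|}{|\beta-a|^2}+\ell^3\Big).
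\]
We insert the last two formulas into the $\eta$-derivative of \eqref{diff}. The error terms contribute $O(\theta\sigma+\sigma d+\ell^3/d)$. The main term can be integrated over $\R$ at the cost of $O(|q|)$, and then computed by residues. We obtain
\begin{equation}\label{U}
U(\al)=c(\al)+\frac{4\bar q}{(\al-\bar a)^3}+O(\theta\sigma+\ell^2)\qquad\text{for }|\xi|\le d/4 .
\end{equation}
In particular, using Cauchy's estimates again,
\begin{equation}\label{Ua}
U(a)=c(a)+i\sigma e^{-i\omega}+O(\theta\sigma+\ell^2),\qquad U'(a)=-\lambda e^{-i\omega}+O(\theta\lambda+1),
\end{equation}
and $|U''|\le C(\lambda+1)/d$ for $|\xi|\le d/8$.

\medskip
\emph{The flux on the small circle.} For a function $u=\sum_{n\in\Z}u_nw^n$ on the circle $|w|=1$, let
\[
[u]=\sup_n(1+|n|)^2|u_n| .
\]
Then $[u\tilde u]\le C[u][\tilde u]$. If $u$ is holomorphic in a fixed annulus around the circle, then $[u]\le C\sup|u|$, the supremum being taken over that annulus. We use this norm on $|\xi|=R$, with $w=R/\xi$. Taylor expansion in $\eta$ gives
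\begin{equation}\label{Jexp}
J=\cH_h(\al,g)+\big(U(a)+U'(a)\xi\big)m+Q,\qquad Q=\big(U-U(a)-U'(a)\xi\big)m+\sum_{k\ge2}H_km^k .
\end{equation}
We have $[m]\le C|q|R^{-2}\le C\theta R$. By \eqref{Hk}, the bound on $U''$, and \eqref{sizes}, the series converges and
\[
[Q]\le C(\lambda+1)\Big(\frac{|q|}d+\frac{|q|^2}{R^4}\Big)\le C\theta(\lambda+1)\frac{|q|}R .
\]
Therefore
\begin{equation}\label{Qn}
Q=\frac{iq}R\sum_{n\in\Z}Q_nw^{n+1}\qquad\text{with}\qquad|Q_n|\le\frac{C\theta(\lambda+1)}{(1+|n|)^2}.
\end{equation}
Define $B=U'(a)+Q_0$ and $A=U'(a)-\frac13\Re B-\theta^{-1}$. By \eqref{Ua} and \eqref{Qn},
\begin{equation}\label{AB}
B=-\lambda e^{-i\omega}+O(\theta\lambda+1),\qquad\Re A\le-\tfrac12(\lambda+1).
\end{equation}

\medskip
\emph{The flux on the outer boundary.} On the set $r/2\le\Im\al\le3r/2$, $|\eta|\le c_0r/2$, the function $\cH_h$ is holomorphic and bounded by $C$. There \eqref{diff} gives
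\[
\cH_h(\al,0)=\int_\T\cK(\al,0;\beta,0)h(\beta)\,d\beta+O\Big(\int_\T h^2\Big).
\]
The last term is $O(|q|^2d^{-3}+\ell^6)=O(\ell^3)$, and $b$ contributes $O(\ell^3)$ to the first. For the periodization of $m$ we move the contour to $\Im\beta=-r/4$, and for that of $m^*$ to $\Im\beta=r/4$. On these lines they are $O(|q|)$. Hence $|\cH_h(\al,0)|\le C\ell^3$.

Now use the norm $[\,\cdot\,]$ on the line $\al=x+ir_t$, with $w=e^{-ix}$. There $[h]\le C\ell^3$. Expanding $\cH_h$ in powers of $\eta$ gives $[J]\le C\ell^3$, that is,
\begin{equation}\label{Jk}
J(x+ir_t)=\sum_{k\in\Z}J_ke^{-ikx}\qquad\text{with}\qquad|J_k|\le\frac{C\ell^3}{(1+|k|)^2}.
\end{equation}

The numbers $U(a)$, $U'(a)$, $Q_n$ and $J_k$ depend continuously on $t$ and on the state, with termwise convergence of sequences. Indeed, the bounds \eqref{state} make the series defining $m$ and $b$ converge uniformly.

\subsection{The equations for the coefficients}

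We claim that $h$ gives an analytic solution of \eqref{muskat} whenever the state is termwise $C^1$ in time and
\begin{equation}\label{system}
\begin{gathered}
\dot a=U(a),\qquad\dot q=Bq,\\
\dot f_n=nAf_n+(n+1)Q_n-Q_0f_n,\qquad\dot b_k=k\theta^{-1}b_k+ikJ_k\qquad(n,k\ge1).
\end{gathered}
\end{equation}
These equations make $\dot f_n$ and $\dot b_k$ bounded, locally in time, so $h$ can be differentiated termwise inside $D$. Thus $E=\pa_th+\pa_\al J$ is periodic, holomorphic in $D$, and real on $\R$.

Consider the Laurent expansion of $E$ around $a$. The terms $\pa_tg$ and $\pa_\al[\cH_h(\al,g)]$ are regular there. By \eqref{Jexp}, \eqref{Qn} and $\dot a=U(a)$, the singular part of $E$ is
\[
i\sum_{n\ge0}\Big[\frac d{dt}\big(qR^nf_n\big)-(n+1)qR^n\big(U'(a)f_n+Q_n\big)\Big]\xi^{-n-2}.
\]
Since $\dot R/R=\frac13\Re B+\theta^{-1}$, every bracket vanishes by \eqref{system}. By symmetry and periodicity, $E$ therefore extends holomorphically to the full strip $|\Im\al|<r_t$.

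We compute the Fourier coefficients of $E$ on a line above the discs. The periodization of $m+m^*$ tends to zero as $\Im\al\to+\infty$, so on that line it contains only the modes $e^{ik\al}$ with $k\ge1$. Hence $E$ has mean zero, and for $k\ge1$ its coefficient of $e^{-ik\al}$ is
\[
\frac d{dt}\big(e^{-kr_t}b_k\big)-ike^{-kr_t}J_k=0 .
\]
As $E$ is real on $\R$, it vanishes identically. The claim follows from Lemma \ref{form}.

\subsection{The fixed point}

We prescribe $|q|$ and the $f_n$ at time $t_-$, and we solve for $a$, $\omega$ and the $b_k$ backwards from $t_0$. Fix $\mu\in\cM$ and put $\mu_1=0$. Let $q_0>0$ be small, depending on $\nu$ and the earlier parameters but not on $\mu$.

Let $\mathcal S$ be the set of tuples $(a,\omega,(f_n),(b_k),L)$ of continuous functions on $[t_-,t_0)$ which satisfy the first four inequalities in \eqref{state}, with $L$ real valued and unrestricted. This is a closed convex subset of a Fr\'echet space, the topology being locally uniform convergence of each component. Given a tuple, define
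\begin{equation}\label{cut}
|q|=\text{the point of }\big[\,2q_0d^3,\ \min\{\tfrac32\ep d^3,2q_0\}\,\big]\text{ closest to }e^L .
\end{equation}
Then $q_0\le\sigma\le\frac34\ep$. Moreover $|q|\le2q_0\le\ell^3$ for $t\le t_*$, and $|q|\le12\ep\ell^3\le\ell^3$ for $t\ge t_*$. So we have a state at each time. We also have
\begin{equation}\label{intsigma}
\int_t^{t_0}\sigma\,dt'\le\tfrac34\ell(t).
\end{equation}
For $t\ge t_*$ this follows from $\sigma\le\frac34\ep$. For $t<t_*$ it holds when $q_0$ is small, by dominated convergence, because $\sigma\le\min\{\ep,216q_0\ell^{-3}\}$.

Define a new tuple by
\begin{gather*}
\tilde a(t)=\al_0-\int_t^{t_0}U(a)\,dt',\qquad\tilde L(t)=\log q_0+\int_{t_-}^t\Re B\,dt',\\
\tilde\omega(t)=-\int_t^{t_0}e^{-\int_t^{t'}\lambda}\,(\Im B-\lambda\omega)\,dt',\qquad
\tilde b_k(t)=-ik\int_t^{t_0}e^{-k(t'-t)/\theta}J_k\,dt',\\
\frac d{dt}\tilde f_n=nA\tilde f_n+(n+1)Q_n-Q_0f_n,\qquad\tilde f_n(t_-)=\mu_n .
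\end{gather*}
It belongs to $\mathcal S$ if $\theta$ is small. Indeed, recall that $\ell$ is nonincreasing and $t_0-t_-\le2\theta^4$. Then \eqref{Ua} and \eqref{intsigma} give
\[
|\tilde a-\gamma|\le\int_t^{t_0}\big(C\ell+(1+C\theta)\sigma\big)\,dt'\le\big(\tfrac34+C\theta\big)\ell\le\tfrac45\ell .
\]
By \eqref{AB} we have $|\Im B-\lambda\omega|\le\lambda(|\omega|^3+C\theta)+C$, and hence
\begin{equation}\label{omega}
|\tilde\omega|\le\sup|\omega|^3+C\theta\le\tfrac1{10}.
\end{equation}
By \eqref{Jk}, $|\tilde b_k|\le C\theta\ell^3k^{-2}\le\ell^3k^{-2}$. Finally, the equation for $\tilde f_n$ has damping at least $\frac n2(\lambda+1)$ by \eqref{AB}, and forcing at most $C\theta(\lambda+1)/n$ by \eqref{Qn}. Therefore
\[
|\tilde f_n|\le\max\{|\mu_n|,C\theta n^{-2}\}\le n^{-2}.
\]

This map from $\mathcal S$ to itself is continuous, because the integrands depend continuously on the tuple and the parts of the integrals near $t_0$ are uniformly small. The latter is clear for $\tilde a$ and $\tilde b_k$. For $\tilde\omega$ it follows from the bound $\lambda\ge3q_0/(4\ep(t_0-t))$ on $[t_*,t_0)$, which makes $\int^{t_0}\lambda$ diverge uniformly. On each compact subinterval, every component of the image and its derivative are bounded uniformly over $\mathcal S$. So the image is relatively compact by the Arzel\`a-Ascoli theorem, and the Schauder-Tychonoff theorem provides a fixed point.

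At the fixed point $\dot a=U(a)$, $\dot L=\Re B$ and $\dot\omega=\Im B$, and the last two equations of \eqref{system} hold. Also $|\omega|\le C\theta$ by \eqref{omega}. To obtain \eqref{system}, it remains to show that the cutoff \eqref{cut} is never active, that is, $|q|=e^L$.

Since $\Re B\le C$, we have $e^L\le\frac32q_0$ at all times. On $[t_-,t_*]$ we have $\lambda\le Cq_0\nu^{-4}\le1$, so also $e^L\ge q_0/2$. Thus on that interval
\[
q_0<\frac{e^L}{2d^3}\le Cq_0\nu^{-3}<\frac34\ep,
\]
and the cutoff is inactive. For $t\ge t_*$, as long as it remains inactive, \eqref{nu}, \eqref{Ua}, \eqref{AB} and $d\le2\theta\ep$ give
\begin{equation}\label{ode}
\dot d=-\ep+\sigma+O(\theta\ep),\qquad
d\,\dot\sigma=\sigma\big(d\Re B-3\dot d\,\big)=\sigma\Big(3\ep-\frac92\sigma+O(\theta\ep)\Big).
\end{equation}
The right-hand side of the second equation is positive at $\sigma=q_0$ and negative at $\sigma=\frac34\ep$. So $\sigma$ never reaches either value, and \eqref{system} holds on all of $[t_-,t_0)$.

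\subsection{End of the proof of Lemma \ref{key}}

We now have an analytic solution $z=\Phi(\al,h)$ for every $\mu\in\cM$.

By \eqref{hbounds}, on $\R$ we have $|h|\le C\ep d$ and $|h'|\le C\ep$, as well as
\[
\|h\|_{H^{3/2}}^2\le\|h\|_{H^1}\|h\|_{H^2}\le C(\sigma d^{1/2}+\ell^3)(\sigma d^{-1/2}+\ell^3)\le C\ep^2 .
\]
The same bounds hold for $z-Z$. Away from $\al_0$, each derivative of $h$ is $O(\ell^3)$ as $t\uparrow t_0$. This proves part 1.

Since $\int^{t_0}dt/d=\infty$ and $\sigma\ge q_0$, equations \eqref{ode} force
\[
\sigma=\tfrac23\ep\,(1+O(\theta)),\qquad d=\tfrac13\ep(t_0-t)(1+O(\theta))
\]
for $t$ close to $t_0$. Recall that $\omega=O(\theta)$ and $R\le C\theta d$. Hence, for real $\al$ with $|\al-\Re a|\le\pi$ and for $j=0,1,2$,
\[
\pa_\al^jh=\pa_\al^j\Big(-8\sigma d\,\frac s{(1+s^2)^2}\Big)+O\big(\theta|q||\xi|^{-2-j}+\ell^3\big).
\]
Now $\pa_\al z=\pa_\al Z+h'\pa_\eta\Phi+O(|h|)$, and $\Im(\overline{\pa_\al z}\,\pa_\eta\Phi)=1$. Consequently $\kappa=h''|\pa_\al z|^{-3}+O(1)$, where $|\pa_\al z|=1+O(\theta+|\xi|)$. This gives \eqref{curv}. For $|s|\le2$ and $t$ close to $t_0$, we have $\pa_\eta\Phi=-1+O(\theta)$ and $\pa_\al Z^1=-\ep(1+O(\theta))$, which gives \eqref{slope}. This proves part 2.

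On $[t_-,t']$ we have $d\ge\Im\gamma-\nu$, which is bounded below as $\nu\to0$. So \eqref{hbounds} shows that $h\to0$ uniformly on a fixed strip. Then $\pa_th=-\pa_\al J\to0$ on a smaller strip. This proves part 3.

Finally, the curve $z(\cdot,t_-)$ determines $h(\cdot,t_-)$. It therefore determines $m(\cdot,t_-)$, which is the singular part of $h$ in the disc $|\al-\gamma(t_-)|<0.9\Im\gamma(t_-)$. Since $f_1(t_-)=0$, the expansion of $m$ at infinity begins with $iq\al^{-2}+2iqa\al^{-3}$. So $m$ determines $q$ and $a$, then $R$, and then all the $f_n(t_-)=\mu_n$. Different $\mu$ thus give different initial curves. \hfill$\Box$

\appendix

\section{Derivation of the conservation law}

We first check \eqref{muskat}. Write $\Gamma=\cot\frac{z(\al)-z(\beta)}2$. The kernel in \eqref{contour} is $\Re\Gamma$, so
\[
\Im\big(\overline{z'(\al)}\,\pa_tz\big)=-\frac1{2\pi}\int_\T\Re\Gamma\ \Im\big(\overline{z'(\al)}z'(\beta)\big)\,d\beta .
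\]
On the other hand,
\[
\pa_\al\psi[z]=\frac1{2\pi}P.V.\int_\T\Re\big(\Gamma z'(\al)\big)\,\pa_\beta z^2\,d\beta .
\]
These two expressions are opposite. Indeed, $\Re(\Gamma z'(\beta))$ is the $\beta$-derivative of a periodic function, so $P.V.\int\Im\Gamma\,\pa_\beta z^2=P.V.\int\Re\Gamma\,\pa_\beta z^1$. An integration by parts also gives
\begin{equation}\label{Pi}
\psi[z]=\Pi+\overline\Pi,\qquad\Pi(\al)=\frac1{4\pi}P.V.\int_\T\Gamma\,z'(\beta)\,z^2(\beta)\,d\beta .
\end{equation}

\begin{proof}[Proof of Lemma \ref{form}]
1. Differentiating $\Im(\overline{\pa_\al\Phi}\,\pa_\eta\Phi)=1$ in time, we find
\[
\pa_\eta\Im\big(\overline{\pa_\al\Phi}\,\pa_t\Phi\big)=\pa_\al\Im\big(\overline{\pa_\eta\Phi}\,\pa_t\Phi\big).
\]
Since $Z$ satisfies \eqref{muskat}, it follows that $\pa_\al\chi=\Im(\overline{\pa_\al\Phi}\,\pa_t\Phi)$. Hence, for $z=\Phi(\al,h)$,
\[
\Im\big(\overline{\pa_\al z}\,\pa_tz\big)=\pa_th+\pa_\al\big[\chi(\al,h(\al))\big].
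\]
At $\eta=h(\al)$, each of the two terms in brackets in \eqref{defH} behaves like $2/(\al-\beta)$ near $\beta=\al$. By Plemelj's formula, as $\Im\al\downarrow0$ their contributions to $\cH_h$ tend to
\begin{equation}\label{plemelj}
\Pi-\tfrac i2z^2\qquad\text{and}\qquad\overline\Pi-\tfrac i2z^2 .
\end{equation}
By \eqref{Pi}, $J=\chi(\al,h)+\psi[z]$ on $\R$, which proves the assertion.

2. For $h=0$, \eqref{chord} allows us to move the contour in \eqref{defH} to $\Im\beta=-2r$. This gives the extension. By part 1, $\cH_0(\al,0)=\chi(\al,0)+\psi[Z]=0$. The two integrals in \eqref{defH} are holomorphic functions of $\Phi$ and of $\Phi^*$, respectively. For real $\al$ and $\eta=0$ we have $\pa_\eta\Phi=i\pa_\al\Phi/|\pa_\al Z|^2$ and $\pa_\eta\Phi^*=-i\pa_\al\Phi^*/|\pa_\al Z|^2$. So \eqref{plemelj} yields
\[
c=\pa_\eta\chi+i\pa_\eta Y+\frac{i\,\pa_\al(\Pi-\overline\Pi)}{|\pa_\al Z|^2}.
\]
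The first and the last term are real, and $\pa_\eta Y=\pa_\al Z^1/|\pa_\al Z|^2$. This is \eqref{imc}.

3. The integral in \eqref{defH} is the integral over the graph of $h$, in the variables $(\beta,\zeta)$, of a one-form $Y\,(F(\Phi)\,d\Phi+G(\Phi^*)\,d\Phi^*)$. Here $F(\Phi)+G(\Phi^*)=\cK$, and by \eqref{chord} both functions are holomorphic on the region between this graph and $\zeta=0$. The differential of the form is $-\cK\,dX\wedge dY=-\cK\,d\beta\wedge d\zeta$. Stokes' theorem gives \eqref{diff}.
\end{proof}

\end{document}
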